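\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Exampleintro}{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\idealm}{{\mathfrak m}}
\newcommand{\idealn}{{\mathfrak n}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divi}{\operatorname{div}}
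\newcommand{\GLG}{\operatorname{Gl}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tensor}{\otimes}

\begin{document}

\title{Modules of covariants and Cohen-Macaulay tensor powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a two-dimensional quotient singularity, the maximal Cohen-Macaulay modules correspond to the representations of the group. We extend this correspondence to all dimensions, and to all log terminal and all strongly $F$-regular singularities: a reflexive module is a module of covariants if and only if its reflexive tensor powers are maximal Cohen-Macaulay. This yields homological criteria for quotient singularities. A complex log terminal singularity is a quotient singularity if and only if infinitely many reflexive symmetric powers of its cotangent module are Cohen-Macaulay. A strongly $F$-regular singularity $R$ is a linearly reductive quotient singularity if and only if $\End_R(R^{1/q})$ is Cohen-Macaulay for one sufficiently large $q$.
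\end{abstract}

\keywords{Module of covariants, maximal Cohen-Macaulay module, quotient singularity, factorial closure, Frobenius}

\subjclass[2020]{13A50, 13C14, 13A35, 14B05, 14E30, 14L30}

\maketitle

\section*{Introduction}

Let $H$ be a finite group acting linearly and without reflections on $S=\C[[X_1,\ldots,X_d]]$, and let $R=S^H$. A representation $W$ of $H$ defines the module of covariants $(S\tensor W)^H$, which is maximal Cohen-Macaulay over $R$. For $d=2$, the theorems of Herzog and Auslander (\cite{herzog}, \cite{auslander}, see also \cite{artinverdier}, \cite{esnault}) give a correspondence between
\begin{enumerate}
\item irreducible representations of $H$,
\item indecomposable maximal Cohen-Macaulay $R$-modules.
\end{enumerate}
For $d\geq 3$ and $H \neq 1$ the second list is longer than the first, and with a single exception it is infinite \cite{auslanderreiten}. Brenner \cite[Section 19]{brenner} asks how to recognize the modules of covariants in this list without referring to $S$. He attaches to a module $M$ its factorial closure $\bigoplus_n(\Sym^nM)^{**}$ and proposes a geometric condition on its spectrum, called fiberflatness.

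In this paper we give a homological answer. The exceptional ring just mentioned already shows what it should be.

\begin{Exampleintro}
Let $H=\Z/(2)$ act by negation on three variables. There are three indecomposable maximal Cohen-Macaulay modules. Two are modules of covariants, and the third is the completion of
\[ M=\bigoplus_{j \text{ odd}}\Gamma({\mathbb P}^2,\Omega(j))\, . \]
The module $(\Sym^2M)^{**}$ comes in the same way from the even twists of $\Sym^2\Omega$. The Euler sequence gives $H^1({\mathbb P}^2,\Sym^2\Omega(2))\cong\C^3$, so $(\Sym^2M)^{**}$ has depth two. In contrast, all reflexive tensor powers of a module of covariants are again modules of covariants.
\end{Exampleintro}

We show that this behavior characterizes the modules of covariants, and $R$ does not have to be an invariant ring for that. Let $R$ be a singularity of any dimension which is of klt type over $\C$, or strongly $F$-regular in positive characteristic. Then there is a finite linearly reductive group scheme $H$ (over $\C$, the fundamental group of the regular locus) and a correspondence between
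\begin{enumerate}
\item irreducible representations of $H$,
\item indecomposable reflexive $R$-modules $M$ such that $(M^{\tensor n})^{**}$ is maximal Cohen-Macaulay for all $n$.
\end{enumerate}
This is Corollary \ref{correspondence}. In dimension two the condition in (2) is empty, and we get back the classical statement. We mention the following refinements and consequences.

\begin{enumerate}
\item
Over $\C$, it is enough that infinitely many graded pieces of the factorial closure are maximal Cohen-Macaulay (Theorem \ref{mainzero}).

\item
In positive characteristic, it is enough to test one reflexive Frobenius pull-back, with an exponent which depends only on $R$ (Theorem \ref{mainp}).

\item
A complex singularity of klt type is a quotient singularity if and only if $(\Sym^n\Omega_R)^{**}$ is maximal Cohen-Macaulay for infinitely many $n$ (Theorem \ref{quotientzero}).

\item
A strongly $F$-regular singularity is a linearly reductive quotient singularity if and only if $\End_R(F^e_*R)$ is maximal Cohen-Macaulay for one $e$ beyond an explicit bound (Theorem \ref{quotientp}).
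\end{enumerate}

The last statement is a version of the theorem of Kunz \cite{kunz} for quotient singularities. It also tells us when the Frobenius provides a non-commutative crepant resolution. For quotient singularities it does so for large $e$, by Toda and Yasuda \cite{todayasuda} and Liedtke and Yasuda \cite{liedtkeyasuda}. The converse was known for toric rings, by Faber, Muller and Smith \cite{fabermullersmith}. Theorem \ref{quotientp} gives it for all strongly $F$-regular singularities.

The proofs rest on one tension. There is a fixed element $c\neq0$ such that multiplication by $c$ factors through a free module on every maximal Cohen-Macaulay module. Applied to the $n$th symmetric power of $M$, this says that $M$ is free up to an $n$th root of $c$. A log terminal singularity tolerates such a small error. Over $\C$ we make this precise by a discrepancy estimate on the frame bundle of $M$. The theorem of Birkar, Cascini, Hacon and McKernan then shows that the ring of functions on the frame bundle is finitely generated, and the finite group appears as the stabilizer of a closed orbit. In positive characteristic a Frobenius splitting of $c$ takes the place of the estimate.

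Several ideas come from earlier work. The element $c$ is classical, see \cite{wang}. Brenner and Caminata \cite{brennercaminata} use reflexive symmetric powers as a substitute for the Frobenius. Our finite generation argument is modeled on the one for Cox rings of Fano varieties in \cite{bchm}, and the use of a closed orbit to find a reductive structure group is in the spirit of \cite{osullivan}. Lemma \ref{frobeniussummand} is a variant of Polstra's theorem on free summands \cite{polstra}. Torsors over big open subsets of strongly $F$-regular singularities, and the linear reductivity of their group schemes, are studied in \cite{carvajal}, \cite{vial} and \cite{tame}; Lemma \ref{trivialcovariant} is close to these papers and to \cite{biswasdossantos}. Two other descriptions of modules of covariants should be compared with ours. For isolated quotient singularities, Iyama \cite{iyama} characterizes them by the vanishing of Ext groups against $S$, which presupposes $S$. On projective klt varieties, flat sheaves are characterized by stability and Chern classes in \cite{gkp}.

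Section \ref{settingsection} fixes the setting and Section \ref{lemmatasection} contains two lemmata. In Section \ref{framesection} we introduce the frame algebra. Sections \ref{finitesection} and \ref{symmetricsection} treat the complex case and Section \ref{frobeniussection} treats positive characteristic; these two parts can be read independently. Section \ref{correspondencesection} states the correspondence, and Section \ref{quotientsection} deals with quotient singularities. We end with examples in Section \ref{examplessection} and questions in Section \ref{questionssection}.

\section{The setting}
\label{settingsection}

Let $K$ be $\C$ or an algebraically closed field of characteristic $p>0$. Let $(R,\idealm)$ be the henselization of the local ring of a normal $K$-variety of dimension $d\geq1$ at a closed point $x$. A \emph{model} of $R$ is a connected affine \'etale neighborhood $X$ of $x$. Any finite amount of data over $R$ is defined over some model. Throughout we assume the following.
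\begin{enumerate}
\item If $K=\C$, then $R$ is \emph{of klt type}: on some model $X$ there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is Kawamata log terminal.
\item If $p>0$, then $R$ is \emph{strongly $F$-regular}: for every $c\neq0$ there are an $e$ and an $R$-linear map $F^e_*R\rightarrow R$ sending $c$ to $1$.
\end{enumerate}
In both cases $R$ is Cohen-Macaulay. Modules over $R$ are finitely generated, and they satisfy the Krull-Schmidt theorem. We write $\add N$ for the class of direct summands of finite direct sums of copies of $N$.

An open subset is \emph{big} if its complement has codimension at least two. A reflexive module is locally free on a big open subset and is the module of sections there. So identities between reflexive modules can be checked on big open subsets, which we shrink when convenient. We set
\[ M^{[\tensor n]}=(M^{\tensor n})^{**},\quad \Sym^{[n]}M=(\Sym^nM)^{**},\quad M^{[q]}=(F^{e*}M)^{**}\, , \]
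the last one in positive characteristic with $q=p^e$. A tensor product without subscript with a representation is taken over $K$.

\begin{Definition}
A \emph{small cover} $(S,H)$ of $R$ consists of a finite linearly reductive group scheme $H$ over $K$ and a finite local $R$-algebra $S$ with an action of $H$, such that
\begin{enumerate}
\item $S^H=R$, and $S$ is a reflexive $R$-module,
\item the closed point of $\Spec S$ is fixed by $H$,
\item $\Spec S\rightarrow\Spec R$ is an $H$-torsor over a big open subset.
\end{enumerate}
A \emph{module of covariants} is an $R$-module isomorphic to $(S\tensor W)^H$ for some small cover and some finite dimensional representation $W$ of $H$. We call $R$ a \emph{quotient singularity} if it has a small cover with $S$ regular.
\end{Definition}

Over $\C$, a small cover is just a Galois extension of normal domains which is \'etale in codimension one. The definition of a quotient singularity is the usual one, namely $\widehat R\cong K[[X_1,\ldots,X_d]]^H$ for a linear action. Indeed, reflections can be removed by the theorem of Chevalley, Shephard and Todd, which holds for linearly reductive group schemes by \cite{satriano}.

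\section{Some lemmata}
\label{lemmatasection}

\begin{Lemma}
\label{coverproperties}
Let $(S,H)$ be a small cover. Then the following hold.
\begin{enumerate}
\item
Every $H$-equivariant finite free $S$-module has the form $S\tensor W$.
\item
The module $(S\tensor W)^H$ is a direct summand of the $R$-module $S\tensor W$. The construction commutes with duals, with reflexive tensor products and with reflexive symmetric powers.
\item
Irreducible representations give pairwise nonisomorphic indecomposable modules. Hence every direct summand of $(S\tensor W)^H$ has the form $(S\tensor W')^H$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Lift the fiber $W$ at the closed point equivariantly and apply the lemma of Nakayama.

(2) The Reynolds operator splits the inclusion, so the module is reflexive. On a big open subset it is the vector bundle associated with the torsor and $W$.

(3) By descent and reflexivity, homomorphisms $(S\tensor W)^H\rightarrow(S\tensor W')^H$ are the same as equivariant $S$-linear maps $S\tensor W\rightarrow S\tensor W'$. Such a map is an isomorphism if and only if its reduction $W\rightarrow W'$ is one. Now apply the lemma of Schur.
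\end{proof}

We say that $c$ \emph{stably annihilates} a module $N$ if multiplication by $c$ on $N$ factors through a finite free module. This means that
\[ c\cdot\Id_N=\sum_i a_i\tensor b_i\quad\text{with } a_i\in N,\ b_i\in N^*\, . \]
For reflexive $N$, the condition does not change when we replace $N$ by $N^*$.

\begin{Lemma}
\label{different}
There is an element $0\neq c\in R$ which stably annihilates every maximal Cohen-Macaulay module.
\end{Lemma}
\begin{proof}
Henselizing a separable Noether normalization of a model gives a regular local subring $A\subseteq R$ over which $R$ is finite and generically \'etale. So there is an element $\sum r_j\tensor r_j'\in R\tensor_AR$ which annihilates the kernel of the multiplication map and for which $c=\sum r_jr_j'\neq0$. For every $R$-module $N$, the map
\[ N\longrightarrow R\tensor_AN,\quad n\longmapsto\sum r_j\tensor r_j'n\, , \]
is $R$-linear, and its composition with $R\tensor_AN\rightarrow N$ is multiplication by $c$. If $N$ is maximal Cohen-Macaulay, then it is free over $A$, so $R\tensor_AN$ is free over $R$.
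\end{proof}

We fix such an element $c$ for the rest of the paper.

\section{The frame algebra}
\label{framesection}

Let $M$ be a reflexive module of rank $r\geq1$ on a model $X$, locally free on the smooth big open subset $U$. Put $V=K^r$ and $G=\GLG_r$. Let $\Fr\rightarrow U$ be the frame bundle of $M$, a $G$-torsor with action from the right. We call
\[ B=\Gamma(\Fr,\cO) \]
the \emph{frame algebra} of $M$. It is a normal domain with $B^G=\Gamma(X,\cO)$, and it does not depend on $U$. Its formation commutes with passing to a smaller model or to $R$. There is no a priori reason for $B$ to be finitely generated.

For a representation $W$ of $G$, let $M_W=(B\tensor W)^G$ be the module of sections of the associated vector bundle. Its elements are the functions $a:\Fr\rightarrow W$ with $a(\varphi g)=g^{-1}a(\varphi)$. We have $M_V=M$, $M_{W^*}=M_W^*$ and $M_{\Sym^nV}=\Sym^{[n]}M$.

\begin{Lemma}
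\label{slice}
Suppose that the following hold.
\begin{enumerate}
\item $B$ is finitely generated.
\item Taking invariants is exact on $G$-equivariant $B$-modules.
\item A point $z\in\Spec B$ in the closed orbit above $x$ has a finite stabilizer $H$.
\end{enumerate}
Then the $R$-module defined by $M$ is a module of covariants.
\end{Lemma}
\begin{proof}
By (1) and (2), the stack ${\mathcal X}=[\Spec B/G]$ has $X$ as its good moduli space, and it has affine diagonal. We use the slice theorem in the form of \cite[Theorem 4.12]{ahr}, which over $\C$ is due to Luna \cite{luna}. It says that the stabilizer $H$ of a closed point of such a stack is linearly reductive, and that \'etale locally on $X$ the stack is the quotient of an affine scheme by $H$, the given point becoming a fixed point. Hence
\[ {\mathcal X}\times_X\Spec R\cong[\Spec S/H]\, ,\quad S^H=R\, . \]
As $H$ is finite, $S$ is finite over $R$. It is local, because its closed points form one orbit and one of them is fixed. Above $U$ we have $\Spec B=\Fr$, so ${\mathcal X}|_U=U$ and $\Spec S$ is a torsor there.

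A vector bundle on ${\mathcal X}$ is an equivariant projective $B$-module. Since $B=\Gamma(\Fr,\cO)$, it has the same sections on ${\mathcal X}$ as on $U$, and this stays true over $R$. Applied to the bundle given by the regular representation of $H$, this shows that $S$ is reflexive. So $(S,H)$ is a small cover. Finally, $B\tensor V$ is a vector bundle on ${\mathcal X}$ whose module of sections is $M$. Over $R$ it has the form $S\tensor W$ by Lemma \ref{coverproperties} (1).
\end{proof}

\section{Finite generation}
\label{finitesection}

Let $K=\C$. It is convenient to measure discrepancies by forms. Let $L$ be a function field and let $\eta\neq0$ be a rational $m$-canonical form of $L$. For a divisorial valuation $w=t\cdot\ord_E$ with $t>0$ we set
\[ A_\eta(w)=t\Bigl(1+\frac1m\ord_E(\eta)\Bigr)\, . \]
If $\divi\eta=-m\Delta$ on a normal variety $X$, then this is the log discrepancy $A_{X,\Delta}(w)$. For $f \in L^\times$ we have $A_{f^m\eta}(w)=A_\eta(w)+w(f)$. By the Hurwitz formula, $A_\eta(w)$ does not change when $w$ is extended to a finite extension of $L$.

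\begin{Lemma}
\label{affinespace}
Let $w$ be a divisorial valuation of $L(y_1,\ldots,y_s)$ with $w(y_i)\geq0$ for all $i$, and suppose that $v=w|_L$ is nontrivial. Put $dy=dy_1\wedge\ldots\wedge dy_s$. Then $v$ is divisorial and $A_{\eta\wedge(dy)^m}(w)\geq A_\eta(v)$.
\end{Lemma}
\begin{proof}
The restriction is divisorial by Abhyankar's inequality. Write $v=t\cdot\ord_D$, where $D$ is a smooth prime divisor on a smooth variety $Y$, chosen so small that $\divi\eta$ is a multiple of $D$. Then $w$ has a center on $Y\times{\mathbb A}^s$, and it takes the value $t$ on a local equation of $D$. The pair $(Y\times{\mathbb A}^s,D\times{\mathbb A}^s)$ is log canonical, so $A_{Y\times{\mathbb A}^s}(w)\geq t$. Adding $\frac tm\ord_D(\eta)$ to both sides gives the claim.
\end{proof}

We use the following case of \cite[Theorem 1.2]{bchm}. If $Y\rightarrow P$ is projective and birational, $P$ is an affine variety and $(Y,\Theta)$ is klt with $\Theta$ rational, then $\bigoplus_{j\geq0}\Gamma(Y,jl(K_Y+\Theta))$ is finitely generated for sufficiently divisible $l$.

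\begin{Theorem}
\label{finitegeneration}
Let $(X,\Delta)$ be an affine klt pair with $K_X+\Delta\sim_\Q0$, and let $M$ be a reflexive module of rank $r$ on $X$. Suppose that a function $c\neq0$ stably annihilates $\Sym^{[n]}M$ for one $n\geq 1$ such that
\[ \Bigl(X,\ \Delta+\frac{2r^2}{n}\divi c\Bigr) \]
is klt. Then the frame algebra $B$ of $M$ is finitely generated.
\end{Theorem}
\begin{proof}
Put $W=\Sym^nV$. By assumption there are equivariant functions $a_i:\Fr\rightarrow W$ and $b_i:\Fr\rightarrow W^*$ with $\sum a_i\tensor b_i=c\cdot\Id_W$. For two frames $\varphi$ and $\varphi g$ over the same point, equivariance gives
\begin{equation}
\label{twoframes}
\begin{aligned}
\sum_i a_i(\varphi)\tensor b_i(\varphi g)&=c\cdot\Sym^n(g)\, ,\\
\sum_i a_i(\varphi g)\tensor b_i(\varphi)&=c\cdot\Sym^n(g^{-1})\, .
\end{aligned}
\end{equation}
Note that the $n$th power of every entry of $g$ is an entry of $\Sym^n(g)$.

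\emph{A model of the frame bundle.} We shrink the big open subset $U$ so that the support of $\Delta$ is smooth on it, and we cover $U$ by finitely many subsets $D(f_j)\subseteq U$. Each $B_{f_j}$ is finitely generated. So there is a finitely generated normal subalgebra $B'\subseteq B$ which contains $\Gamma(X,\cO)$ and the coordinates of all $a_i$ and $b_i$, and which satisfies $B'_{f_j}=B_{f_j}$ for all $j$. In $P=\Spec B'$, the preimage of $U$ is $\Fr$. Let $Y\rightarrow P$ be a projective resolution which is an isomorphism over $\Fr$, such that $E=Y\setminus\Fr$ is a divisor and $\Delta_Y+E$ has simple normal crossing support. Here $\Delta_Y$ is the closure of the pull-back of $\Delta$ to $\Fr$.

Choose a rational $m$-canonical form $\eta$ on $X$ with $\divi\eta=-m\Delta$. The form $\theta=\det(g)^{-r}\bigwedge dg_{kl}$ on $G$ is invariant on both sides, so it generates the relative canonical bundle of $\Fr\rightarrow U$. For $\tilde\eta=\eta\wedge\theta^m$ we get
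\begin{equation}
\label{canonical}
K_Y+\Delta_Y+E\sim_\Q\sum_jA_{\tilde\eta}(\ord_{E_j})\,E_j\, ,
\end{equation}
where the $E_j$ are the components of $E$. We claim that all coefficients on the right are positive.

\emph{The estimate.} Let $w=\ord_{E_j}$, let $Q$ be the function field of $X$ and let $v=w|_Q$. This valuation has a center on $X$. The center lies outside $U$, so $v$ is nontrivial. Fix an extension of $w$ to the field $\overline Q\tensor_Q\C(\Fr)$, again called $w$.

The subring $C$ generated by $B'$ and the discrete valuation ring $\cO_v$ is contained in $\cO_w$. Hence $C$ is faithfully flat and of finite type over $\cO_v$, and it has a quasi-section by \cite[17.16.2]{ega}. So there is an $\cO_v$-algebra homomorphism from $C$ to a valuation ring of $\overline Q$ which dominates $\cO_v$. All these valuation rings are conjugate over $Q$, so we may take the one given by $w$. The generic fiber of $\Spec C$ is that of $\Fr$. We have thus found a frame $\varphi$ of $M$, defined over a finite extension $Q'$ of $Q$, such that all coordinates of $a_i(\varphi)$ and $b_i(\varphi)$ have $w\geq0$. We enlarge $Q'$ so that it contains a root $\gamma=c^{1/n}$.

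Write the generic frame as $\varphi g$, so that $Q'\tensor_Q\C(\Fr)=Q'(g_{kl})$. The coordinates of $a_i(\varphi g)$ and $b_i(\varphi g)$ lie in $B'$, so they have $w\geq0$ as well. By (\ref{twoframes}), all entries of the two matrices
\[ y=\gamma g\quad\text{and}\quad y'=\gamma g^{-1} \]
have $w\geq0$. From $\det y\cdot\det y'=\gamma^{2r}$ we get $w(\det y)\leq\frac{2r}{n}v(c)$. As a relative form, $\theta$ equals $\det(y)^{-r}\bigwedge dy_{kl}$. Lemma \ref{affinespace}, applied to $Q'(y_{kl})$, now gives
\[ A_{\tilde\eta}(w)\geq A_{X,\Delta}(v)-r\cdot w(\det y)\geq A_{X,\Delta}(v)-\frac{2r^2}{n}v(c)>0\, . \]
This proves the claim.

\emph{Conclusion.} For a small rational $\epsilon>0$, the pair $(Y,\Delta_Y+(1-\epsilon)E)$ is klt. By (\ref{canonical}), its log canonical divisor is $\Q$-linearly equivalent to an effective divisor $D$ whose support is all of $E$. Therefore $\bigoplus_j\Gamma(Y,jlD)$ is finitely generated for suitable $l$. This algebra maps onto $\bigcup_j\Gamma(Y,jlD)=\Gamma(Y\setminus E,\cO)=B$.
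\end{proof}

\section{Symmetric powers}
\label{symmetricsection}

\begin{Theorem}
\label{mainzero}
Let $K=\C$ and let $R$ be of klt type. For a reflexive $R$-module $M$, the following are equivalent.
\begin{enumerate}
\item $M$ is a module of covariants.
\item $M^{[\tensor n]}$ is maximal Cohen-Macaulay for all $n$.
\item $\Sym^{[n]}M$ is maximal Cohen-Macaulay for infinitely many $n$.
\item Some nonzero element of $R$ stably annihilates $\Sym^{[n]}M$ for infinitely many $n$.
\end{enumerate}
\end{Theorem}
\begin{proof}
A small cover $S$ is again of klt type, hence Cohen-Macaulay, by \cite[5.20 and 5.22]{kollarmori}. So (1) implies (2) by Lemma \ref{coverproperties}. Symmetric powers are direct summands of tensor powers, so (2) implies (3). Lemma \ref{different} shows that (3) implies (4).

Suppose (4), with an element $c'$, and let $r\geq1$ be the rank of $M$. Choose a model $X$ on which $M$ and $c'$ are defined, with a klt boundary $\Delta$ such that $K_X+\Delta\sim_\Q0$. Choose an $n$ as in (4) which is so large that $(X,\Delta+\frac{2r^2}{n}\divi c')$ is klt. After passing to a smaller model, which preserves this, $c'$ stably annihilates $\Sym^{[n]}M$ on $X$. By Theorem \ref{finitegeneration}, the frame algebra $B$ is finitely generated. Since $G$ is linearly reductive, conditions (1) and (2) of Lemma \ref{slice} hold. It remains to show that the stabilizer $H$ of a point $z$ in the closed orbit above $x$ is finite.

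Assume that it is not. As $H$ is reductive, it contains a one-dimensional torus. This torus defines a $\Z$-grading on the noetherian domain $B_R=B\tensor_{\Gamma(X,\cO)}R$, with $R$ in degree zero. Let $\idealn$ be the ideal generated by the homogeneous elements of nonzero degree. These elements vanish at the fixed point $z$, so $\idealn$ is a proper ideal. Let $N \geq 1$ bound the absolute values of the degrees of a finite homogeneous system of generators of $B_R$ over $R$. Then a homogeneous element of degree $j$ lies in $\idealn^{\lceil|j|/N\rceil}$.

Choose a basis of $V$ consisting of weight vectors, such that $e_1$ has a weight $\kappa\neq0$. For any $n$ as in (4), we look at the diagonal entry belonging to $e_1^n$ in the equation $c'\cdot\Id=\sum a_i\tensor b_i$. It reads $c'=\sum\alpha_i\beta_i$, where $\alpha_i \in B_R$ is the coefficient of $e_1^n$ in $a_i$. By equivariance, $\alpha_i$ is homogeneous of degree $\pm n\kappa$. Hence $c'\in\idealn^{\lceil n/N\rceil}$ for infinitely many $n$. Krull's intersection theorem gives $c'=0$, a contradiction.
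\end{proof}

\begin{Corollary}
Let $K=\C$ and let $M$ be a reflexive $R$-module. If infinitely many graded pieces of the factorial closure $\bigoplus_n\Sym^{[n]}M$ are maximal Cohen-Macaulay, then all of them are. In this case the factorial closure is a finitely generated $R$-algebra, and all fibers of its spectrum over $\Spec R$ have the same dimension.
\end{Corollary}
\begin{proof}
By Theorem \ref{mainzero} and Lemma \ref{coverproperties}, the factorial closure is the invariant algebra $(S\tensor\Sym W)^H$, over which $S\tensor\Sym W$ is finite.
\end{proof}

So these modules are fiberflat in the sense of \cite{brenner}.

\section{Frobenius pull-backs}
\label{frobeniussection}

Let $p>0$. We call a reflexive module $M$ \emph{finitely trivial} if $(M\tensor_RT)^{**}$ is a free $T$-module for some finite extension $R\subseteq T$ of normal domains. This class is closed under direct sums, reflexive tensor products and reflexive Frobenius pull-backs. Since $R$ is strongly $F$-regular, every such extension splits as a map of $R$-modules \cite{hhsplitting}.

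\begin{Lemma}
\label{trivialmcm}
A finitely trivial module is maximal Cohen-Macaulay.
\end{Lemma}
\begin{proof}
Let $(M\tensor_RT)^{**}\cong T^r$. By \cite{hunekelyubeznik}, there is a finite extension $T\subseteq T'$, which we may take normal, such that $H^i_\idealm(T)\rightarrow H^i_\idealm(T')$ is zero for $i<d$. The composition $M\rightarrow T^r\rightarrow T'^r=(M\tensor_RT')^{**}$ splits, because $R\rightarrow T'$ does. Hence $H^i_\idealm(M)=0$ for $i<d$.
\end{proof}

\begin{Lemma}
\label{trivialcovariant}
A reflexive module is finitely trivial if and only if it is a module of covariants.
\end{Lemma}
\begin{proof}
The module $(S\tensor W)^H$ is trivialized by the normalization of a component of $S$.

Conversely, let $M \neq 0$ be finitely trivial. We choose a model $X$, a finite surjective morphism $X'\rightarrow X$ from a normal variety and a retraction $\sigma:\Gamma(X',\cO)\rightarrow\Gamma(X,\cO)$, such that $M$ becomes trivial on the preimage $U'$ of $U$. Then $\Fr\times_UU'\cong U'\times G$, and this variety is finite over $\Fr$. Its ring of functions is $\tilde B=\Gamma(X'\times G,\cO)$. We check the conditions of Lemma \ref{slice}.

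The ring $\tilde B$ is finitely generated and integral over $B$. By the lemma of Artin and Tate, $B$ is finitely generated and $\tilde B$ is finite over $B$.

The map $\sigma$ induces an equivariant $B$-linear retraction $\tilde B\rightarrow B$. So the functor $N\mapsto N^G$ on equivariant $B$-modules is a direct summand of the functor $N\mapsto(N\tensor_B\tilde B)^G$. The latter is right exact, since $X'\times G$ is a torsor over the affine variety $X'$. Hence the former is exact.

Finally, the stabilizer of a point of $\Spec B$ acts freely on its fiber in $X'\times G$, which is finite and nonempty. So the stabilizer is finite.
\end{proof}

\begin{Lemma}
\label{periodic}
Let $M$ and $N$ be reflexive, and suppose that $M^{[q]}\in\add N$ for infinitely many $q$. Then $M$ is finitely trivial.
\end{Lemma}
\begin{proof}
There are only finitely many modules of a given rank in $\add N$, so $M^{[q_1]}\cong M^{[q_1q_2]}$ for some $q_1$ and some $q_2>1$. On a big open subset, the frames of $M^{[q_1]}$ which are compatible with this isomorphism form a torsor under the finite group $\GLG_r({\mathbb F}_{q_2})$, as in \cite{langestuhler}. Hence $M^{[q_1]}$ is trivialized by a finite normal extension $T$, and $M$ is trivialized by $T^{1/q_1}$.
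\end{proof}

\begin{Lemma}
\label{frobeniussummand}
Let $M$ be reflexive and $q=p^e$.
\begin{enumerate}
\item If $M^{[q]}$ is maximal Cohen-Macaulay, then so is $M$.
\item Suppose that $c'$ stably annihilates $M^{[q]}$ and that $\phi(c')=1$ for some $R$-linear map $\phi:F^e_*R\rightarrow R$. Then $M\in\add F^e_*R$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By the projection formula, $F^e_*M^{[q]}=(M\tensor_RF^e_*R)^{**}$. This module contains $M$ as a direct summand because $R$ is $F$-split, which gives (1). In (2), the composition
\[ M\longrightarrow F^e_*M^{[q]}\xrightarrow{\,F^e_*(c')\,}F^e_*M^{[q]}\xrightarrow{\,1\tensor\phi\,}M \]
is the identity, and the map in the middle factors through a direct sum of copies of $F^e_*R$.
\end{proof}

From now on, $e_0$ denotes an exponent for which some map $F^{e_0}_*R\rightarrow R$ sends the element $c$ of Lemma \ref{different} to $1$, and $q_0=p^{e_0}$. By Lemma \ref{frobeniussummand} (2), we have for reflexive $M$
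\begin{equation}
\label{finitelist}
c\text{ stably annihilates }M^{[q_0]}\ \Longrightarrow\ M\in\add F^{e_0}_*R\, .
\end{equation}
By Lemmata \ref{different}, \ref{trivialmcm} and \ref{trivialcovariant}, every module of covariants therefore belongs to $\add F^{e_0}_*R$.

\begin{Theorem}
\label{mainp}
Let $p>0$ and let $R$ be strongly $F$-regular. There is a number $e_1$, depending only on $R$, such that the following are equivalent for every reflexive $R$-module $M$.
\begin{enumerate}
\item $M$ is a module of covariants.
\item $M^{[\tensor n]}$ is maximal Cohen-Macaulay for all $n$.
\item $M^{[p^e]}$ is maximal Cohen-Macaulay for all $e$.
\item $M^{[p^e]}$ is maximal Cohen-Macaulay for one $e\geq e_1$.
\end{enumerate}
\end{Theorem}
\begin{proof}
By Lemma \ref{trivialcovariant}, (1) means that $M$ is finitely trivial. So (1) implies (2), (3) and (4) by Lemma \ref{trivialmcm}, and (3) implies (4).

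We define $e_1$ and show that (4) implies (1). Let $N_1,\ldots,N_s$ be those indecomposable summands of $F^{e_0}_*R$ which are not finitely trivial. By Lemma \ref{periodic}, for each $i$ there is a $j_i$ with $N_i^{[p^{j_i}]}\notin\add F^{e_0}_*R$. Set $e_1=e_0+\max\{0,j_1,\ldots,j_s\}$. If (4) holds, then $M^{[p^j]}$ is maximal Cohen-Macaulay for all $j\leq e_1$ by Lemma \ref{frobeniussummand} (1). By (\ref{finitelist}), we have $M^{[p^j]}\in\add F^{e_0}_*R$ for all $j\leq e_1-e_0$. So $M$ is a direct sum of indecomposable summands of $F^{e_0}_*R$, and no $N_i$ occurs. Hence $M$ is finitely trivial.

Now suppose (2), with $M$ of rank $r\geq1$, and let $q=p^e$. Let $\St$ be the Steinberg module of $G=\GLG_r$ with highest weight $(q-1)(r-1,\ldots,1,0)$, and let $V^{(e)}$ be the Frobenius twist of $V$. Both $\St$ and $\St\tensor V^{(e)}$ are simple and induced, by \cite[II.3.17--3.19]{jantzen}, so they are tilting modules. Their highest weights are partitions with distinct parts. A tilting module whose highest weight is a $p$-regular partition of $n$ is a direct summand of $V^{\tensor n}$, see \cite{brundankleshchev}. Therefore
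\[ N=M_{\St}\quad\text{and}\quad N'=(N\tensor_RM^{[q]})^{**}=M_{\St\tensor V^{(e)}} \]
are maximal Cohen-Macaulay.

Let $I$ be the image of the pairing $N\tensor_RN^*\rightarrow R$. As $c$ stably annihilates $N$, we have $cN\subseteq IN$, so $c$ is integral over $I$. The ideal $I$ has a reduction $J$ with $d$ generators. The Brian\c con-Skoda theorem of \cite[Theorem 5.4]{hhtight} puts $c^d$ in the tight closure of $J$, which is $J$. So $c^d\in I$, and multiplication by $c^d$ on $M^{[q]}$ factors through a direct sum of copies of $N'$. Hence $c^{d+1}$ stably annihilates $M^{[q]}$, for every $q$.

Choose $e'$ such that some map $F^{e'}_*R\rightarrow R$ sends $c^{d+1}$ to $1$. Lemma \ref{frobeniussummand} (2) gives $M^{[q]}\in\add F^{e'}_*R$ for all $q$. So $M$ is finitely trivial by Lemma \ref{periodic}.
\end{proof}

\section{Correspondence}
\label{correspondencesection}

\begin{Corollary}
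\label{correspondence}
Let $R$ be of klt type over $\C$ or strongly $F$-regular. There is a small cover $(S,H)$ such that $W\mapsto(S\tensor W)^H$ induces a bijection between the isomorphism classes of
\begin{enumerate}
\item irreducible representations of $H$,
\item indecomposable reflexive $R$-modules all of whose reflexive tensor powers are maximal Cohen-Macaulay.
\end{enumerate}
Over $\C$, the group $H$ is the fundamental group of the regular locus of $\Spec R$. If $R$ is a quotient singularity, then one can take any small cover with $S$ regular.
\end{Corollary}
\begin{proof}
By Theorem \ref{mainzero}, Theorem \ref{mainp} and Lemma \ref{coverproperties}, it is enough to find one small cover from which all modules of covariants arise.

Over $\C$, the fundamental group of the regular locus is finite by \cite{braun}, and we normalize $R$ in the universal covering. Every small cover is \'etale over the regular locus by purity of the branch locus, so it is dominated by this one. A regular small cover is the universal one, again by purity.

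For $p>0$, there are only finitely many indecomposable modules of covariants, as they all lie in $\add F^{e_0}_*R$. Their direct sum is a module of covariants by Lemma \ref{trivialcovariant}, and we take a small cover for it. If $(S,H)$ is a small cover with $S$ regular, then $F^{e_0}_*R$ is a summand of the free $S$-module $F^{e_0}_*S$. Since $S=(S\tensor K[H])^H$, all modules of covariants arise from $(S,H)$.
\end{proof}

Thus the modules of covariants form the largest class of maximal Cohen-Macaulay modules which is closed under reflexive tensor products.

\section{Quotient singularities}
\label{quotientsection}

We apply the correspondence to the modules which detect regularity. Let $\Omega_R$ denote the reflexive hull of the module of K\"ahler differentials.

\begin{Theorem}
\label{quotientzero}
Let $K=\C$ and let $R$ be of klt type. Then the following are equivalent.
\begin{enumerate}
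\item $R$ is a quotient singularity.
\item $\Sym^{[n]}\Omega_R$ is maximal Cohen-Macaulay for all $n$.
\item $\Sym^{[n]}\Omega_R$ is maximal Cohen-Macaulay for infinitely many $n$.
\end{enumerate}
The same holds with the tangent module $\Omega_R^*$ in place of $\Omega_R$.
\end{Theorem}
\begin{proof}
By Theorem \ref{mainzero}, each of (2) and (3) says that $\Omega_R$ is a module of covariants, and this property is invariant under duals. For a small cover $(S,H)$, the reflexive pull-back of $\Omega_R$ is $\Omega_S$. If $S$ is regular, then $\Omega_S$ is free, and $\Omega_R=\Omega_S^H$ is a module of covariants by Lemma \ref{coverproperties} (1).

Conversely, if $\Omega_R\cong(S\tensor W)^H$, then $\Omega_S$ is free. In particular the canonical divisor of $S$ is trivial. As $S$ is of klt type, it is klt. A klt singularity with a free tangent module is regular by \cite[Theorem 6.1]{gkkp}.
\end{proof}

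In positive characteristic $H$ need not be reduced, and we need a substitute for the pull-back of differentials.

\begin{Lemma}
\label{freeovercover}
Let $(S,H)$ be a small cover and let $N$ be a finitely generated $S$-module. If $N\cong(S\tensor W)^H$ as an $R$-module, then $N$ is free over $S$.
\end{Lemma}
\begin{proof}
Let $C_\bullet$ be a resolution of the residue field of $S$ by equivariant finite free $S$-modules. It exists because the closed point is fixed. Over a big open subset $U \subseteq \Spec R$ on which $S$ is a torsor, $C_\bullet$ is the pull-back of a complex ${\mathcal C}_\bullet$ of vector bundles. The terms of $C_\bullet\tensor_SN$ are reflexive over $R$, so
\[ C_\bullet\tensor_SN=\Gamma(U,{\mathcal C}_\bullet\tensor_{\cO_U}\widetilde N)\, . \]
The right-hand side depends only on the $R$-module structure of $N$. Hence it is isomorphic to $(C_\bullet\tensor W)^H$, which is exact in positive degrees by linear reductivity. So $\Tor_1^S(K,N)=0$.
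\end{proof}

Recall that $e_0$ is any exponent for which some map $F^{e_0}_*R\rightarrow R$ sends the element $c$ of Lemma \ref{different} to $1$.

\begin{Theorem}
\label{quotientp}
Let $p>0$, let $R$ be strongly $F$-regular and fix $e>e_0$. Then the following are equivalent.
\begin{enumerate}
\item $R$ is a quotient singularity.
\item $\End_R(F^e_*R)$ is a maximal Cohen-Macaulay $R$-module.
\item $F^e_*R$ is a module of covariants.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $(S,H)$ be a small cover with $S$ regular. Then $F^e_*R$ is a summand of the free $S$-module $F^e_*S$, so it is a module of covariants. By Lemma \ref{coverproperties}, its endomorphism module is one as well. So (1) implies (2).

Suppose (2), and let $q=p^e$. For $N\in\add F^e_*R$, the module
\[ \Hom_R(N,F^e_*R)=F^e_*\bigl((N^{[q]})^*\bigr) \]
is maximal Cohen-Macaulay. So $c$ stably annihilates $(N^{[q]})^*$ and hence $N^{[q]}$. By (\ref{finitelist}) and since $R$ is $F$-split, we get
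\[ N^{[q/q_0]}\in\add F^{e_0}_*R\subseteq\add F^e_*R\, . \]
As $q/q_0>1$, we can iterate and find infinitely many Frobenius pull-backs of $F^e_*R$ in $\add F^e_*R$. Now Lemma \ref{periodic} and Lemma \ref{trivialcovariant} give (3).

Suppose (3), say $F^e_*R\cong(S\tensor W)^H$. The $R$-module $S$ is a module of covariants, so it belongs to $\add F^{e_0}_*R$. Therefore
\[ F_*S\in\add F^{e_0+1}_*R\subseteq\add F^e_*R\, . \]
By Lemma \ref{coverproperties} (3), the $R$-module $F_*S$ has the form $(S\tensor W')^H$. By Lemma \ref{freeovercover} it is free over $S$, so $S$ is regular by the theorem of Kunz \cite{kunz}.
\end{proof}

\begin{Remark}
A non-commutative crepant resolution is maximal Cohen-Macaulay by definition. So a strongly $F$-regular singularity for which $\End_R(F^e_*R)$ is such a resolution, for one $e>e_0$, is a quotient singularity. The ring $\End_R(F^e_*R)$ is also the ring of differential operators of level $e$. The tangent version of Theorem \ref{quotientzero} is the parallel statement about symbols of differential operators.
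\end{Remark}

\section{Examples}
\label{examplessection}

\begin{Example}
Let $R$ be the singularity at the origin of $XY-UV=0$ and let $L=(X,U)$. The powers $L^{[\tensor n]}$, $n\in\Z$, are maximal Cohen-Macaulay exactly for $|n|\leq1$. So $L$ passes the first test and fails all later ones, in accordance with the fact that it has infinite order in the divisor class group. For $p>0$ and large $e$, both $L$ and $L^*$ are summands of $F^e_*R$. Hence $\End_R(F^e_*R)$ contains $L^{[\tensor2]}$ as a summand and is not Cohen-Macaulay, as Theorem \ref{quotientp} predicts.
\end{Example}

\begin{Example}
The hypothesis on the singularity cannot be weakened to log canonical. On the normal cone over a complex elliptic curve, every reflexive module is maximal Cohen-Macaulay. A nontorsion line bundle of degree zero gives a module of rank one with infinite order in the divisor class group, and this is not a module of covariants. The cone has a valuation of log discrepancy zero, so the estimate in Theorem \ref{finitegeneration} has no room.
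\end{Example}

\section{Questions}
\label{questionssection}

The following points are not settled by our arguments.

\begin{Question}
Over $\C$, is it enough in Theorem \ref{mainzero} to test one symmetric power, with an exponent depending only on $R$? Theorem \ref{finitegeneration} needs only one power, but our proof that the stabilizer is finite uses infinitely many.
\end{Question}

\begin{Question}
Does Corollary \ref{correspondence} hold for BCM-regular rings of mixed characteristic?
\end{Question}

\begin{Question}
Which isolated complex singularities of dimension at least three, not of klt type, have the property that all $\Sym^{[n]}\Omega_R$ are maximal Cohen-Macaulay?
\end{Question}

\end{document}
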